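\documentclass{article}
\usepackage[scale=.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Fano manifolds with transcendental stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

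\begin{abstract}
By a theorem of Liu--Xu--Zhuang, the stability threshold (or $\delta$-invariant) of an $n$-dimensional Fano variety is rational if it is less than $1+1/n$. We construct smooth Fano varieties whose stability threshold is transcendental. They exist in every large dimension $n$ with $\delta<1+C/n$, for an absolute constant $C$, and their thresholds are dense in $[1,\infty)$.
\end{abstract}

\section{Introduction}

This article shows that the stability threshold of a Fano manifold can be a transcendental number.

Tian introduced the $\alpha$-invariant as a criterion for the existence of K\"ahler--Einstein metrics \cite{Tian87}, and asked whether it is already determined by the sections of one finite power of the anticanonical bundle \cite[Question 1]{Tian90}. Such an invariant is in particular rational. Birkar proved that the $\alpha$-invariant of a Fano variety is attained at a finite level when it is at most $1$ \cite[Theorem 1.7]{Bir}. The level $k$ invariants $\alpha_k$ are constant on toric Fano manifolds \cite{JR}, while Jin found a polarized surface on which they never stabilize \cite{Jin}. In all these cases the limit is rational.

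The $\alpha$-invariant only gives a sufficient condition. The invariant that decides K-stability is the stability threshold $\delta(X)=\lim_k\delta_k(X)$ of Fujita--Odaka and Blum--Jonsson \cite{FO,BJ} (Definition \ref{def}). It is also the optimal constant in the Moser--Trudinger inequality on $X$ \cite{Zha}. Jin--Rubinstein--Tian placed $\alpha$ and $\delta$ at the two ends of a single family of thresholds, and studied the convergence of their level $k$ approximations \cite{JRT}. Each $\delta_k(X)$ is rational. The weakest form of Tian's question for $\delta$, in his original setting, is therefore the following.

\begin{question}\label{question}
    Let $X$ be a Fano manifold. Is $\delta(X)=\delta(-K_X)$ rational, or at least algebraic?
\end{question}

Rationality holds when $X$ is not K-stable \cite{BLZ}. More generally, Liu--Xu--Zhuang proved it for every $n$-dimensional log Fano pair with $\delta<1+1/n$, as a consequence of their finite generation theorem \cite[Theorems 1.1, 1.2]{LXZ}. In the other direction, Abban--Zhuang showed that the \emph{local} threshold of a cubic surface equals $9/(25-8\sqrt6)$ at certain points, and that this number is the global threshold of a log Fano pair with a suitable boundary \cite{AZ}. Irrational local thresholds also occur on del Pezzo surfaces of degree two \cite{EA}. On a smooth del Pezzo surface without boundary, however, the global threshold is rational.

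Our main result answers both parts of Question \ref{question} in the negative.

\begin{theorem}\label{main theorem}
    For every $n\geq10^5$ there is an $n$-dimensional Fano manifold $X$ such that $\delta(X)$ is transcendental and
    $$
        \delta(X)<1+\frac{10^5}{n}.
    $$
    Moreover, the transcendental numbers that occur as stability thresholds of Fano manifolds are dense in $[1,\infty)$.
\end{theorem}

Thus the bound $1+1/n$ of Liu--Xu--Zhuang is optimal up to a constant factor in front of $1/n$, even for smooth varieties without boundary. We have not tried to optimize the constant or the dimension. Theorem \ref{Fano main} gives an exact formula for $\delta(X)$, which shows that $1/\delta(X)\in\QQ+\QQ\log2$. The manifolds are K-stable, hence K\"ahler--Einstein, and $\delta_k(X)\neq\delta(X)$ for every $k$. The threshold is computed by a prime divisor over $X$. No such divisor has a finitely generated associated graded ring, since finite generation would make the threshold rational.

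Each $X$ is a double cover of $\PP^N\times\PP^N\times\PP^m$. The logarithm comes from the self-product $E\times E\subset\PP^2\times\PP^2$ of a plane cubic. The round nef cone of this surface is a known source of irrationality, going back to Cutkosky \cite{Cut}. K\"uronya--Lozovanu--Maclean used it to construct a non-polyhedral Okounkov body on $\PP^2\times\PP^2$ \cite{KLM1} and a transcendental volume function \cite{KLM2}. In a similar way we find one valuation whose expected vanishing order is transcendental. The main task is then to make this valuation the global minimizer on a \emph{smooth Fano} variety. We arrange that one fiber of the branch divisor over $\PP^m$ is very singular along the diagonal of $E\times E$, and we choose the degrees so that the threshold of this fiber is just below that of $\PP^m$. The lower bound uses the compatible bases of \cite{AZ}, the proof of Zhuang's product theorem \cite{Zhu}, and a convexity argument of Xu--Zhuang \cite{XZ}.

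\bigskip
\noindent\textbf{Organization.}
Section \ref{prelim} collects general lemmas, and \S\ref{setup} constructs $X$. The transcendental expected vanishing order is computed in \S\ref{vanishing}. In \S\ref{estimates} we compare all valuations on $\PP^N\times\PP^N$ with the distinguished one, and in \S\ref{branch} we deduce a sharp inequality for the branch divisor. The formula for $\delta(X)$ and Theorem \ref{main theorem} are proved in \S\ref{computation}.

\section{Preliminaries}\label{prelim}

\subsection{Log canonical pairs and \texorpdfstring{$\delta$}{delta}-invariants}

We work over $\CC$. A \emph{valuation} on a smooth variety $Y$ always means a valuation $u=c\ord_F$, where $c>0$ and $F$ is a prime divisor over $Y$. Its log discrepancy is denoted by $A(u)$. The restriction of $u$ to a subfield containing $\CC$ is again of this form, or is trivial \cite[Lemma 4.1]{BHJ}. All invariants of the trivial valuation are set to zero.

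The divisor of a section $s$ is written $(s)$. Let $\Delta$ be a formal sum of effective divisors and nonzero ideals, with nonnegative real coefficients. The pair $(Y,\Delta)$ is \emph{lc} at a point $p$ if $u(\Delta)\leq A(u)$ for all $u$ whose center contains $p$, and \emph{klt} at $p$ if these inequalities are strict. We use adjunction and its inversion \cite{Kaw} in the following form. If $T$ is the zero locus of some local coordinates $t_1,\ldots,t_j$ and is not contained in the support of $\Delta$, then $(Y,\Delta+\sum(t_i))$ is lc at $p\in T$ if and only if $(T,\Delta|_T)$ is. In particular, being lc is an open condition in a smooth proper family.

\begin{definition}\label{def}
    Let $L$ be an ample line bundle on a smooth projective variety $Y$, and $n_k:=h^0(Y,kL)$. A \emph{basis type divisor} of level $k$ is a divisor $D=\frac1{kn_k}\sum_i(s_i)$, where $s_1,\ldots,s_{n_k}$ is a basis of $H^0(Y,kL)$. Set
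    $$
        S_k(L;u):=\max_Du(D),\qquad \delta_k(L):=\min_D\lct(D),
    $$
    and let $S(L;u)$ and $\delta(L)$ be the limits as $k\to\infty$. The number $S(L;u)$ is the \emph{expected vanishing order} of $u$.
\end{definition}

\begin{theorem}[{\cite[Corollary 3.6, Theorem 4.4]{BJ}}]\label{BJ}
    These limits exist, and $\delta(L)=\inf_uA(u)/S(L;u)$. For each $\epsilon>0$ and all $k\geq k_0(\epsilon)$, we have $S_k(L;u)\leq(1+\epsilon)S(L;u)$ for every $u$.
\end{theorem}

A basis is \emph{compatible} with a filtration if each subspace in the filtration is spanned by part of the basis. Any two filtrations of a finite-dimensional vector space have a common compatible basis \cite[Lemma 3.1]{AZ}. The maximum defining $S_k(L;u)$ is attained by every basis compatible with the filtration induced by $u$.

\subsection{Initial terms}

Let $W\subset Y$ be a smooth subvariety. Let $v$ be a monomial valuation with positive integer weights $w_i$ on local equations $x_i$ of $W$, and let $\fa_\lambda:=\{h\mid v(h)\geq\lambda\}$. The \emph{weighted normal cone} $C_v:=\Spec\bigoplus_\lambda\fa_\lambda/\fa_{\lambda+1}$ is locally the product of $W$ with an affine space. Taking initial forms, an effective divisor $\Delta$ on $Y$ gives an effective divisor $\ini\Delta$ on $C_v$.

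\begin{lemma}\label{initial}
    \textup{(a)} If $(C_v,\ini\Delta)$ is lc, then $(Y,\Delta)$ is lc along $W$. This remains true if the same multiple of an ideal generated by monomials in the $x_i$ is added to both pairs.

    \textup{(b)} If $(Y,\Delta)$ is lc and $v(\Delta)=A(v)$, then $(C_v,\ini\Delta)$ is lc.
\end{lemma}
\begin{proof}
    The substitution $x_i=s^{w_i}x_i'$ defines a smooth family $\mathcal Y\to\CC$ with central fiber $C_v$, and a morphism $\mathcal Y\to Y\times\CC$ that is an isomorphism over $s\neq0$. Its Jacobian vanishes to order $A(v)$ along $C_v$. The pullback of $\Delta$ is $\Delta'+v(\Delta)C_v$, where $\Delta'|_{C_v}=\ini\Delta$. Part (a) is inversion of adjunction along $C_v$. In (b), $(\mathcal Y,\Delta'+C_v)$ is the crepant pullback of the lc pair $(Y\times\CC,\Delta\times\CC+Y\times\{0\})$, so adjunction applies.
\end{proof}

\begin{lemma}\label{lex}
    \textup{(a)} If $x^\beta$ is the lexicographically smallest monomial of a function $h$ in local coordinates at $p$, and $c\beta_i\leq1$ for all $i$, then $c(h)$ is lc at $p$. In particular, if a polynomial $h$ has degree at most $k$ in each variable, then $\frac1k(h)$ is lc everywhere.

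    \textup{(b)} For all $k$ and $u$, we have $A(u)\geq(m+1)S_k(\cO(1);u)$ on $\PP^m$, and $A(u)\geq(N+1)S_k(\cO(1,1);u)$ on $\PP^N\times\PP^N$.
\end{lemma}
\begin{proof}
    For suitable weights, $x^\beta$ is the initial form of $h$. So (a) follows from Lemma \ref{initial}(a). For (b), take affine coordinates at a point of the center of $u$, and a basis compatible with $u$ and with the lexicographic filtration. Each monomial of level $k$ is the leading monomial of exactly one basis element. The average exponent of each coordinate is thus $k/(m+1)$, respectively $k/(N+1)$, and (a) applies.
\end{proof}

\subsection{Products}

The next lemma adapts the proof of the product theorem in \cite{Zhu}.

\begin{lemma}\label{product}
    Let $T,B$ be smooth varieties, $u$ a valuation on $T\times B$, and $u_B$ its restriction to $\CC(B)$. Let $\Delta$ be an effective divisor on $T\times B$ whose support contains no fiber $T\times\{t\}$, and write $\Delta_t$ for its restriction to this fiber. Let $(p,t)$ be a general point of the center of $u$.

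    \textup{(a)} If $(T,\Delta_t)$ is lc at $p$, then $A(u)-u(\Delta)\geq A(u_B)$.

    \textup{(b)} Let $T,B$ be projective, with ample line bundles $L_T,L_B$, and let $\tau>0$. If $A(w)-w(\Delta_t)\geq\tau S(L_T;w)$ for all valuations $w$ on $T$, then
    $$
        A(u)-u(\Delta)\geq A(u_B)+\tau\big(S(L_T\boxtimes L_B;u)-S(L_B;u_B)\big).
    $$
\end{lemma}
\begin{proof}
    Write $u_B=c\ord_F$, where $F$ is a smooth divisor on a smooth proper birational model $B'\to B$. Let $(p,t')$ be a general point of the center of $u$ on $T\times B'$. Then $t'$ is a general point of $F$. If $u_B$ is trivial, take $B'=B$ and omit $F$ below; then $t'$ is a general point of $B$.

    (a) By inversion of adjunction, $(T\times B',\Delta+T\times F)$ is lc at $(p,t')$. Thus $A_{T\times B'}(u)-u(\Delta)\geq c$. Now add $u(K_{B'/B})=A(u_B)-c$ to both sides.

    (b) Let $\nu$ be the lexicographic valuation of a full flag on $B'$ starting with $F$. Choose a basis $(e_i)$ of $H^0(B,kL_B)$ with $\nu(e_1)<\nu(e_2)<\cdots$. It is compatible with $u_B$. Choose a basis $(s_{ij})$ of $H^0(T,kL_T)\otimes H^0(B,kL_B)$ compatible with $u$ and with the subspaces $H^0(T,kL_T)\otimes\langle e_i,e_{i+1},\ldots\rangle$, so that for fixed $i$ the $s_{ij}$ give a basis of the $i$-th graded piece.

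    Fix $i$ and expand the $s_{ij}/e_i$ in a basis of $H^0(T,kL_T)$. The matrix of coefficients has entries in the valuation ring of $\nu$, and is invertible modulo its maximal ideal. It is therefore regular and invertible at $t'$. Hence
    $$
        \Gamma:=\frac1{kn_k}\sum_{i,j}(s_{ij}/e_i)
    $$
    is effective near $T\times\{t'\}$, and restricts there to an average of basis type divisors of $L_T$. Moreover $u(\Gamma)=S_k(L_T\boxtimes L_B;u)-S_k(L_B;u_B)$. Given $0<\tau'<\tau$, Theorem \ref{BJ} shows that $(T,\Delta_t+\tau'\Gamma_{t'})$ is lc for large $k$. Apply the argument of (a) to $\Delta+\tau'\Gamma$, and let $k\to\infty$ and $\tau'\to\tau$.
\end{proof}

\subsection{Double covers}

We need the following consequence of the summation formula for multiplier ideals \cite{Tak,JM}.

\begin{theorem}\label{summation}
    Let $h$ lie in the ideal $(h_1,\ldots,h_j)$ of the local ring of a smooth variety at a scheme-theoretic point. If $c(h)$ is klt at this point, then so is $\sum c_i(h_i)$ for some $c_i\geq0$ with $\sum c_i=c$.
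\end{theorem}

Indeed, the multiplier ideal of $(h_1,\ldots,h_j)^c$ is the sum of the multiplier ideals of all such divisors $\sum c_i(h_i)$. The use of this formula in part (b) below follows \cite[\S3]{XZ}.

\begin{lemma}\label{cover}
    Let $\pi:X\to Y$ be a double cover of smooth projective varieties, branched along a smooth divisor $G\sim2M$, where $\pi_*\cO_X=\cO_Y\oplus\cO_Y(-M)$ and $M$ is effective. Let $L$ be ample on $Y$.

    \textup{(a)} If a valuation $v$ on $X$ restricts to $u$ on $Y$, then $A(v)=A(u)-\frac12u(G)$ and $S(\pi^*L;v)\geq S(L;u)$.

    \textup{(b)} Suppose that $A(u)-\frac12u(G)\geq\tau S(L;u)$ for all $u$ on $Y$, where $\tau>0$. Then $A(v)\geq\tau S(\pi^*L;v)$ for every $v$ on $X$ whose center lies in the ramification divisor.
\end{lemma}
\begin{proof}
    Let $\theta\in H^0(X,\pi^*M)$ define the ramification divisor. The eigenspace decomposition for the covering involution is
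    \begin{equation}\label{eigenspaces}
        H^0(X,k\pi^*L)=H^0(Y,kL)\oplus\theta H^0(Y,kL-M).
    \end{equation}

    (a) The first formula is the ramification formula. For the second, fix $j$ and a nonzero section $s$ of $jL-M$. The subspace $H^0(Y,kL)\oplus\theta sH^0(Y,(k-j)L)$ has asymptotically full dimension in \eqref{eigenspaces}. Take $u$-compatible bases of its two summands.

    (b) Let $v'$ be the image of $v$ under the involution. It has the same center as $v$. Take a basis $(s_i)$ of \eqref{eigenspaces} compatible with $v$ and $v'$, and put $\mu_i:=v(s_i)+v'(s_i)$. The span of the $s_i$ with $\mu_i\geq\mu$ equals
    $$
        \sum_{\lambda+\lambda'\geq\mu}\{s\mid v(s)\geq\lambda,\ v'(s)\geq\lambda'\},
    $$
    so it is preserved by the involution. Choose a basis $(e_i)$ of eigenvectors compatible with this filtration, and let $D$ be its basis type divisor.

    By \eqref{eigenspaces}, $D=\pi^*D_Y$ for a $\QQ$-divisor $D_Y$. Embedding $H^0(Y,kL-M)$ in $H^0(Y,kL)$ by a section of $M$, we get
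    $$
        u(D_Y)\leq\frac{2h^0(Y,kL)}{h^0(X,k\pi^*L)}S_k(L;u)+\frac{u(G)}{2k}.
    $$
    The first fraction tends to $1$, and $\frac12u(G)\leq A(u)-\frac12u(G)$ since $G$ is smooth. By Theorem \ref{BJ} and the ramification formula, $(X,\tau'D)$ is klt for any fixed $0<\tau'<\tau$ and large $k$.

    The product $h:=\prod e_i$ is a linear combination of products $h_j$ of the $s_i$, each satisfying
    $$
        v(h_j)+v'(h_j)\geq\sum\mu_i=2kn_kS_k(\pi^*L;v).
    $$
    Apply Theorem \ref{summation} at the generic point of the common center, with $c=\tau'/(kn_k)$. Evaluating $v$ and $v'$ on the resulting klt divisor gives $2\tau'S_k(\pi^*L;v)<A(v)+A(v')=2A(v)$. Let $k\to\infty$ and $\tau'\to\tau$.
\end{proof}

\section{Construction of the Fano manifold}\label{setup}

Fix positive integers $b,\ell,N,m$ such that
\begin{equation}\label{parameters}
    \ell\geq b+20,\qquad N\geq250\ell,\qquad2N+1\leq m\leq3N,\qquad\ell\mid m+1,
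\end{equation}
and put
\begin{equation}\label{derived}
    \begin{gathered}
        r:=\frac\ell b,\qquad b':=\frac{m+1}r,\qquad e:=m+1-b',\qquad d:=2(N+1-b),\\
        \kappa:=2N-12-2\ell,\qquad a:=2\kappa+54=4N+30-4\ell.
    \end{gathered}
\end{equation}
All of these except $r$ are positive integers, and $d\geq\kappa+54$.

Let $P:=\PP^N\times\PP^N$ and $H:=\cO_P(1,1)$, with homogeneous coordinates
$$
    [x_0:x_1:x_2:z_3:\cdots:z_N],\qquad[y_0:y_1:y_2:z'_3:\cdots:z'_N].
$$
Let $I$ and $I'$ be the ideal sheaves generated by the $z_i$ and by the $z_i'$. Their common zero locus is $P_0:=\PP^2\times\PP^2$. Fix a smooth plane cubic $E=\{F=0\}$, and write $F_1:=F(x)$ and $F_2:=F(y)$. Let $\Sigma:=E\times E\subset P_0$, and let $W\subset\Sigma$ be the diagonal.

Near a point of $W$, after dehomogenizing, we have local coordinates
\begin{equation}\label{coordinates}
    (\xi,\varphi,F_1,F_2,z,z').
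\end{equation}
Here $\xi$ and $\varphi$ are functions of $x$ and $y$ only, $\varphi|_\Sigma$ is a local equation of $W$, and $\xi$ restricts to a coordinate on $W$. Let $V$ be the monomial valuation centered on $W$ with weight $9$ on $F_1,F_2$ and weight $1$ on $\varphi$ and on all $z_i,z_i'$. Its valuation ideals are $\sum_{i,j}F_1^iF_2^jI_W^{\lambda-9(i+j)}$, where nonpositive powers denote the unit ideal, so $V$ does not depend on the choices. The same weights define a valuation $V_0$ on $P_0$. We have
$$
    A(V_0)=19,\qquad A(V)=2N+15.
$$

Let $\fb:=(F_1,F_2)+I_W^9$. Its zero locus is $W$, it is a monomial ideal in the coordinates \eqref{coordinates}, and $V(\fb)=9$. The ideal $I_W$ is generated by $F_1$, the $z_i,z_i'$ and the minors $x_iy_j-x_jy_i$. Hence $\fb\otimes9H$ is globally generated, and so is $I^\kappa I'^\kappa\fb^6\otimes dH$. Let
$$
    f\in H^0\big(P,I^\kappa I'^\kappa\fb^6\otimes dH\big)
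$$
be a general section. The divisor $(f)$ is reduced, by Bertini's theorem.

\begin{lemma}\label{general}
    Let $g_1,\ldots,g_m\in H^0(P,dH)$ be general, and let $\Lambda$ be their span. Then:

    \textup{(a)} the $g_i$ have no common zero;

    \textup{(b)} no nonzero element of $\Lambda$ vanishes identically on $W$;

    \textup{(c)} if $(t_1,\ldots,t_m)\neq0$, then $t_0f+\sum t_ig_i$ defines an lc divisor on $P$.
\end{lemma}
\begin{proof}
    Part (a) holds because $m>\dim P$. Part (b) holds because $H^0(P,dH)$ surjects onto $H^0(E,\cO_E(2d))$, which has dimension $6d\geq m$.

    A hypersurface is lc at a singular point where its Hessian has rank at least $2$, as one sees by restricting to a plane. Since $dH$ separates $2$-jets, the sections that do not define an lc divisor lie in a subset of codimension at least $2N^2-N+1>m$. For each $t\in\PP^m$ as in (c), the map $(g_i)\mapsto t_0f+\sum t_ig_i$ is a surjective affine map. Counting dimensions gives (c).
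\end{proof}

By Lemma \ref{general}(a), the divisor $\{t_0f+\sum t_ig_i=0\}\subset P\times\PP^m$ is a projective bundle over $P$, so it is smooth. Let $B:=\PP^m$. Let $\psi=[\psi_0:\cdots:\psi_m]:B\to\PP^m$ be a morphism given by forms of degree $2e$, composed with a general automorphism of the target. By Kleiman's transversality theorem, $\psi$ is \'etale over $[1:0:\cdots:0]$ and
$$
    G:=\Big\{\psi_0f+\sum_{i=1}^m\psi_ig_i=0\Big\}\subset Y:=P\times B
$$
is smooth. We call the finitely many points of $\psi^{-1}([1:0:\cdots:0])$ \emph{special}. The fiber $G_t$ equals $(f)$ if $t$ is special, and is lc otherwise.

Finally, let $\pi:X\to Y$ be the double cover branched along $G\in|\cO_Y(d,d,2e)|$. Then
\begin{equation}\label{anticanonical}
    -K_X=\pi^*L,\qquad L:=bH\boxtimes L_B,\qquad L_B:=\cO_B(b').
\end{equation}
So $X$ is a Fano manifold of dimension $2N+m$. Since $-K_B=rL_B$, Lemma \ref{lex}(b) gives
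\begin{equation}\label{base}
    A(w)\geq rS(L_B;w)\quad\text{for every valuation $w$ on $B$}.
\end{equation}

\section{A transcendental expected vanishing order}\label{vanishing}

In this section we compute $S(H;V)$. Let $f_1,f_2$ be the classes of the fibers of the two projections of $\Sigma$. Then $f_1^2=f_2^2=W^2=0$ and $f_1\cdot f_2=f_1\cdot W=f_2\cdot W=1$. The line bundle $\cO_\Sigma(\alpha,\beta)(-\lambda W)$ has class $3\alpha f_1+3\beta f_2-\lambda W$. Its degrees on $f_1,f_2$ are $3\beta-\lambda$ and $3\alpha-\lambda$, and its Euler characteristic is
\begin{equation}\label{chi}
    (3\alpha-\lambda)(3\beta-\lambda)-\lambda^2=9\alpha\beta-3\lambda(\alpha+\beta).
\end{equation}
As $\Sigma$ is an abelian surface, these three numbers are nonnegative if the bundle has a nonzero section. If all three are positive, the bundle is ample and has no higher cohomology.

\begin{lemma}\label{lifting}
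    Every nonzero $\bar h\in H^0(\Sigma,\cO(\alpha,\beta))$ has a lift $h\in H^0(P_0,\cO(\alpha,\beta))$ with $V_0(h)=\ord_W\bar h$.
\end{lemma}
\begin{proof}
    Lifts exist because $E$ is projectively normal, and every lift has $V_0(h)\leq\lambda:=\ord_W\bar h$. We may assume $\lambda>0$. Let $\fa_\lambda$ be the valuation ideal of $V_0$, and $\fj:=(F_1,F_2)$. Every lift is a section of $\fa_\lambda+\fj$.

    Suppose that a lift $h$ is a section of $\fa_\lambda+\fj^q$, where $q\geq1$. If $9q\geq\lambda$, then $\fj^q\subset\fa_\lambda$ and we are done. Otherwise put $\lambda':=\lambda-9q$. Then
    $$
        \frac{\fa_\lambda+\fj^q}{\fa_\lambda+\fj^{q+1}}\otimes\cO(\alpha,\beta)=\bigoplus_{i+j=q}F_1^iF_2^j\cdot\cO_\Sigma(\alpha-3i,\beta-3j)\big|_{\lambda'W}.
    $$
    Since $\bar h\neq0$, we have $(3\alpha-\lambda)(3\beta-\lambda)\geq\lambda^2$, with both factors positive. Also
    $$
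        3(\alpha-3i)-\lambda'\geq3\alpha-\lambda,\qquad3(\beta-3j)-\lambda'\geq3\beta-\lambda,\qquad0<\lambda'<\lambda.
    $$
    By \eqref{chi}, $\cO_\Sigma(\alpha-3i,\beta-3j)(-\lambda'W)$ is ample, and its $H^1$ vanishes. So each component of the class of $h$ extends to $\Sigma$, and then lifts to a form $h_{ij}$ on $P_0$. The lift $h-\sum F_1^iF_2^jh_{ij}$ is a section of $\fa_\lambda+\fj^{q+1}$. The lemma follows by induction on $q$.
\end{proof}

\begin{proposition}\label{S of V}
    We have $S(H;V)=2+J$, where
    \begin{equation}\label{J def}
        J:=\frac32N^2(N-1)^2\int_0^1\!\!\int_0^1\frac{\alpha^2\beta^2(1-\alpha)^{N-2}(1-\beta)^{N-2}}{\alpha+\beta}\,d\alpha\,d\beta.
    \end{equation}
    Moreover $0<J\leq\frac3{2(N+1)}$, and $J\in\QQ+\QQ_{>0}\log2$. In particular $J$ is transcendental.
\end{proposition}
\begin{proof}
    For each $\alpha,\beta\geq0$, choose a basis of $H^0(\Sigma,\cO(\alpha,\beta))$ compatible with $\ord_W$, and lift it by Lemma \ref{lifting}. Since $z,z',F_1,F_2$ is a regular sequence, the products
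    $$
        z^\mu z'^{\mu'}F_1^iF_2^jh,\qquad|\mu|+3i+\alpha=|\mu'|+3j+\beta=k,
    $$
    where $h$ runs over the lifts of bidegree $(\alpha,\beta)$, form a basis of $H^0(P,kH)$. The value of $V$ on such a product is $|\mu|+|\mu'|+9(i+j)+\ord_W\bar h$. The basis is compatible with $V$. Indeed, in a linear combination, consider the terms of smallest value, and among them those with $(\mu,\mu',i,j)$ lexicographically smallest. Their initial forms cannot cancel, because the $\bar h$ form a compatible basis.

    By \eqref{chi}, for $\alpha,\beta>0$ the sections of $\cO_\Sigma(\alpha,\beta)$ vanishing to order at least $\lambda$ along $W$ form a space of dimension $9\alpha\beta-3\lambda(\alpha+\beta)$ when this number is positive, and of dimension zero when it is negative. Hence the average of $\ord_W\bar h$ in bidegree $(\alpha,\beta)$ is
    $$
        \frac32\cdot\frac{\alpha\beta}{\alpha+\beta}+O(1).
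    $$
    The number of lifts $h$ of this bidegree is $3\alpha\cdot3\beta$. So, as $k\to\infty$, the vectors $(\mu,3i,\alpha)/k$ and $(\mu',3j,\beta)/k$ become independent, and each is distributed on the standard simplex with density proportional to its last coordinate. The last coordinate has density $N(N-1)\alpha(1-\alpha)^{N-2}$ and mean $2/(N+1)$. Each of the other $N-1$ coordinates has mean $1/(N+1)$. Thus $(|\mu|+9i)/k$ has limiting mean $(N-2+3)/(N+1)=1$, and likewise for the second factor. This proves $S(H;V)=2+J$. The upper bound on $J$ follows from $\alpha\beta/(\alpha+\beta)\leq(\alpha+\beta)/4$.

    Splitting the square along its diagonal gives
    $$
        \int_0^1\!\!\int_0^1\frac{\alpha^i\beta^j}{\alpha+\beta}\,d\alpha\,d\beta=\frac1{i+j+1}\int_0^1\frac{s^i+s^j}{1+s}\,ds\in\frac{(-1)^i+(-1)^j}{i+j+1}\log2+\QQ.
    $$
    So for $Q\in\QQ[\alpha,\beta]$, the coefficient of $\log2$ in the integral of $Q/(\alpha+\beta)$ is $\int_0^1\big(Q(s,-s)+Q(-s,s)\big)ds$. For $J$ this coefficient is
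    $$
        3N^2(N-1)^2\int_0^1s^4(1-s^2)^{N-2}\,ds>0.
    $$
    Finally, $\log2$ is transcendental by the Hermite--Lindemann theorem.
\end{proof}

\section{Estimates on \texorpdfstring{$\PP^N\times\PP^N$}{PN x PN}}\label{estimates}

We measure how far a valuation $u$ on $P$ is from a multiple of $V$ by means of
\begin{equation}\label{rho zeta Phi}
    \begin{gathered}
        \rho(u):=\tfrac19u(\fb),\qquad\zeta(u):=u(I)+u(I')-2\rho(u),\\
        \Phi(u):=A(u)-(N-2)\big(u(I)+u(I')\big)-19\rho(u)=A(u)-(N-2)\zeta(u)-(2N+15)\rho(u).
    \end{gathered}
\end{equation}
Since $\fb$ contains $I^9$ and $I'^9$, we have $\zeta\geq0$. Also $\rho(V)=1$ and $\zeta(V)=\Phi(V)=0$.

Let $Z:=\sum_i(z_i)+\sum_i(z_i')$, and note that
\begin{equation}\label{Z bound}
    (N-2)\big(u(I)+u(I')\big)\leq u(Z).
\end{equation}
A divisor on $P_0$ defines a divisor on $P$ with the same equation, which we denote by the same letter. It is important that the constant $\epsilon$ in the next lemma does not depend on $N$.

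\begin{lemma}\label{uniform}
    Let $\Gamma\sim_\QQ\cO(3,3)$ be an effective $\QQ$-divisor on $P_0$. Put $\gamma:=V_0(\Gamma)$ and $\epsilon:=1/57$. Then $\epsilon\gamma\leq1$, and the pair
    $$
        \Big(P,\ Z+\epsilon\Gamma+\tfrac{19-\epsilon\gamma}9\cdot\fb\Big)
    $$
    is lc.
\end{lemma}
\begin{proof}
    Write $\Gamma=\frac1k(h)$, with $h$ of bidegree $(3k,3k)$. By Lemma \ref{lex}(a), the pairs $(P_0,\frac13\Gamma)$ and $(P,Z+\epsilon\Gamma)$ are lc. The first gives $\gamma\leq3A(V_0)=57$. The second proves the lemma outside $W$.

    Fix a point of $W$ and center the coordinates \eqref{coordinates} there. The $V_0$-initial form of $h$ is a sum of terms $c(\xi)\varphi^iF_1^{j_1}F_2^{j_2}$ with $i+9j_1+9j_2=k\gamma$. The normal bundle of $W$ in $\Sigma$ is trivial, so each coefficient $c$ is a global section of $\cO(3k-3j_1,3k-3j_2)|_W$. This bundle has degree at most $18k$. Hence the lexicographically smallest monomial $\xi^q\varphi^iF_1^{j_1}F_2^{j_2}$ of the initial form has $q\leq18k$. It is the initial form of $h$ for suitable positive weights on all the coordinates. By Lemma \ref{initial}(a), we may replace $h$ by this monomial.

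    The numbers $\epsilon q/k,\epsilon i/k,\epsilon j_1/k,\epsilon j_2/k$ are at most $1$. As $\fb$ contains $\varphi^9,F_1,F_2$, every valuation $w$ centered near our point satisfies
    $$
        \frac{19-\epsilon\gamma}9w(\fb)\leq\Big(1-\frac{\epsilon i}k\Big)w(\varphi)+\Big(1-\frac{\epsilon j_1}k\Big)w(F_1)+\Big(1-\frac{\epsilon j_2}k\Big)w(F_2).
    $$
    So the value of $w$ on our boundary is at most its value on the sum of all coordinate hyperplanes, which is at most $A(w)$.
\end{proof}

\begin{proposition}\label{three bounds}
    For every valuation $u$ on $P$ and every nonzero $g\in\Lambda$,
    \begin{align}
        0\leq u(g)&\leq19d\,\Phi(u),\label{g bound}\\
        S(H;u)&\leq(2+J)\rho(u)+\zeta(u)+\frac{57}{N+1}\Phi(u),\label{S bound}\\
        u(f)&\leq a\rho(u)+\kappa\zeta(u)+\Phi(u).\label{f bound}
    \end{align}
    In particular $\Phi\geq0$ and $V(f)=a$.
\end{proposition}
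\begin{proof}
    The torus that rescales the $z_i$ and $z_i'$ preserves $I,I',\fb$. We degenerate divisors along its one-parameter subgroups with positive weights, and use that being lc is an open condition.

    The divisor $\frac3d(g)$ degenerates to $\Gamma:=\frac3d(g|_{P_0})$, and $V_0(\Gamma)=0$ by Lemma \ref{general}(b). By Lemma \ref{uniform} and \eqref{Z bound}, the boundary
    $$
        (N-2)\cdot II'+\tfrac{19}9\cdot\fb+\epsilon\Gamma
    $$
    is lc. It remains so when $\Gamma$ is replaced by $\frac3d(g)$. This is \eqref{g bound}.

    Next fix $k$, and choose weights for which the monomials $z^\mu z'^{\mu'}$ with $|\mu|,|\mu'|\leq k$ have distinct weights. Take a basis of $H^0(P,kH)$ compatible with $u$ and with the weight filtration. Let $D$ be its basis type divisor. The lowest weight terms of the basis elements again form a basis, and have the form $z^\mu z'^{\mu'}h(x,y)$. The average exponent of each $z_i$ and $z_i'$ in them is $k/(N+1)$. Thus $D$ degenerates to a basis type divisor
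    $$
        D_0=\frac{Z+\Gamma}{N+1},
    $$
    with $\Gamma$ as in Lemma \ref{uniform}. Writing $\gamma=V_0(\Gamma)$, we have
    \begin{equation}\label{gamma bound}
        \frac{2(N-2)+\gamma}{N+1}=V(D_0)\leq S_k(H;V).
    \end{equation}
    By Lemma \ref{uniform} and \eqref{Z bound}, the boundary
    $$
        (1-\epsilon)(N-2)\cdot II'+\tfrac{19-\epsilon\gamma}9\cdot\fb+\epsilon(N+1)D_0
    $$
    is lc. It remains so when $D_0$ is replaced by $D$. Evaluating $u$ on it gives
    $$
        (N+1)S_k(H;u)=(N+1)u(D)\leq\big(2(N-2)+\gamma\big)\rho(u)+(N-2)\zeta(u)+57\Phi(u).
    $$
    Now use \eqref{gamma bound} and Proposition \ref{S of V}, and let $k\to\infty$. This proves \eqref{S bound}.

    Finally, on a log resolution of $I,I',\fb$, the pullback of $(f)$ is the divisor of $I^\kappa I'^\kappa\fb^6$ plus a general member $R$ of a base point free linear system. The crepant pullback of $(N-2)\cdot II'+\frac{19}9\cdot\fb$ has simple normal crossing support, and its coefficients are at most $1$ because $\Phi\geq0$. By Bertini's theorem, both properties persist after adding $R$. Hence $u(R)\leq\Phi(u)$, which is \eqref{f bound}. It gives $V(f)\leq a$, and $V(f)\geq2\kappa+54=a$ by the choice of $f$.
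\end{proof}

\section{The branch divisor}\label{branch}

Define $\delta_0$ by
\begin{equation}\label{delta0}
    \frac1{\delta_0}=\frac1r+\frac{bJ}{2\ell+ma},\qquad\text{equivalently}\qquad\delta_0=\frac{2\ell+ma}{b(2+J)+ma/r}.
\end{equation}
The goal of this section is the following inequality.

\begin{theorem}\label{pair}
    Every valuation $u$ on $Y$ satisfies $A(u)-\frac12u(G)\geq\delta_0S(L;u)$.
\end{theorem}

Over a special point we obtain it as the average of two inequalities, in which the coefficient of $G$ is slightly below and slightly above $\frac12$. Put
$$
    c_0:=\frac{2N+15}a=\frac12+\frac{2\ell}a,\qquad\eta:=2m\Big(1-\frac{\delta_0}r\Big),\qquad c_+:=c_0+\eta,\qquad c_-:=c_0-\frac{2\delta_0b(2+J)}a.
$$
By \eqref{delta0},
\begin{equation}\label{average}
    c_-+c_+=1.
\end{equation}
Also $0<1-\delta_0/r<\ell J/(ma)$ and $a>3N$. With \eqref{parameters} and Proposition \ref{S of V}, this yields
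\begin{equation}\label{numerics}
    0<\eta N<\frac1{250},\qquad0.49<c_-<\frac12<c_0<c_+<0.51,\qquad\frac{\delta_0b}N<\frac1{250}.
\end{equation}

\begin{lemma}\label{special fiber}
    \textup{(a)} $A(u)-c_-u(f)\geq2\delta_0S(bH;u)$ for every valuation $u$ on $P$.

    \textup{(b)} $(P,c_0(f)+\eta(g))$ is lc for every nonzero $g\in\Lambda$.

    \textup{(c)} $(P,c_+(f))$ is lc outside $W$.
\end{lemma}
\begin{proof}
    For $c,\tau,\sigma\geq0$, \eqref{rho zeta Phi} and Proposition \ref{three bounds} give
    \begin{multline*}
        A(u)-c\,u(f)-\tau S(H;u)-\sigma u(g)\geq\big(2N+15-ca-\tau(2+J)\big)\rho(u)\\
        +(N-2-c\kappa-\tau)\zeta(u)+\Big(1-c-\frac{57\tau}{N+1}-19d\sigma\Big)\Phi(u).
    \end{multline*}
    When the coefficient of $\rho$ vanishes, the coefficient of $\zeta$ equals $\frac12(54c+\tau J-19)$, because $a=2\kappa+54$. This exceeds $3$ if $c>0.49$.

    For (a), take $(c,\tau,\sigma)=(c_-,2\delta_0b,0)$. The coefficient of $\rho$ vanishes, and by \eqref{numerics} that of $\Phi$ exceeds $\frac12-\frac{114}{250}>0$.

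    For (b), take $(c_0,0,\eta)$. The coefficient of $\rho$ vanishes, and since $d\leq2N$ that of $\Phi$ exceeds $0.49-\frac{38}{250}>0$.

    For (c), take $(c_+,0,0)$. If the center of $u$ is not contained in $W$, then $\rho(u)=0$. The coefficient of $\zeta$ exceeds $3-\eta\kappa>0$, and that of $\Phi$ is $1-c_+>0$.
\end{proof}

Let $o\in B$ be a special point, and let $t_1,\ldots,t_m$ be affine coordinates on $B$ centered at $o$. Let $\hat V$ be the monomial valuation on $Y$, centered on $W\times\{o\}$, that has the weights of $V$ on $P$ and weight $a$ on each $t_i$. Its weighted normal cone is $C_V\times\CC^m$. Since $\psi$ is \'etale at $o$ and $V(f)=a$, the initial form of the equation of $G$ is
\begin{equation}\label{initial G}
    f_0+h,\qquad f_0:=\ini f,\qquad h:=\sum_{i=1}^mt_i\,g_i'|_W,
\end{equation}
where $g_1',\ldots,g_m'$ is a basis of $\Lambda$. In particular $\hat V(G)=a$.

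\begin{proposition}\label{plus}
    If the center of $u$ lies in $P\times\{o\}$, then
    $$
        A(u)-c_+u(G)\geq\Big(1-\frac\eta m\Big)S(-K_B;u_B)=(2\delta_0-r)S(L_B;u_B).
    $$
\end{proposition}
\begin{proof}
    If the center is not contained in $W\times\{o\}$, this follows from Lemma \ref{special fiber}(c), Lemma \ref{product}(a) and \eqref{base}. Suppose that it is.

    Let $D$ be a basis type divisor of $-K_B$ of level $k$, compatible with $u_B$ and with $\ord_o$. Its tangent cone $D_0$ at $o$ comes from a basis of homogeneous polynomials in $t$. So $D_0$ is invariant under rescaling $t$, and $(\CC^m,D_0)$ is lc by Lemma \ref{lex}(b). It suffices to prove that
    \begin{equation}\label{cone pair}
        \Big(C_V\times\CC^m,\ c_+(f_0+h)+\big(1-\tfrac\eta m\big)D_0\Big)\quad\text{is lc}.
    \end{equation}
    Indeed, Lemma \ref{initial}(a) then gives $A(u)-c_+u(G)\geq(1-\frac\eta m)S_k(-K_B;u_B)$, and we let $k\to\infty$.

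    For nonzero $g\in\Lambda$ we have $V(c_0(f)+\eta(g))=c_0a=A(V)$. By Lemma \ref{special fiber}(b) and Lemma \ref{initial}(b), the pair $(C_V,c_0(f_0)+\eta(g|_W))$ is lc. Let $\tilde B$ be the blow-up of $\CC^m$ at the origin, with exceptional divisor $E_o$. On $C_V\times\tilde B$ we have $(h)=E_o+(\tilde h)$, and $\tilde h$ restricts on each fiber over $\tilde B$ to $g|_W$ for some nonzero $g\in\Lambda$. Let $w$ be a valuation on $C_V\times\CC^m$, with restriction $w_B$ to $\CC^m$. Apply Lemma \ref{product}(a) over $\tilde B$ to $c_0(f_0)+\eta(\tilde h)$, and add $(m-1-\eta)w(E_o)$ to both sides. With log discrepancies now taken before the blow-up, this gives
    $$
        A(w)-c_0w(f_0)-\eta w(h)\geq A(w_B)-\eta w_B(E_o)\geq\Big(1-\frac\eta m\Big)A(w_B)\geq\Big(1-\frac\eta m\Big)w(D_0).
    $$
    The middle step uses $A(w_B)\geq m\,w_B(E_o)$.

    Let $\mathfrak c$ be the ideal generated by $f_0$ and $h$. Since $c_+w(\mathfrak c)\leq c_0w(f_0)+\eta w(h)$, the boundary $c_+\cdot\mathfrak c+(1-\frac\eta m)D_0$ is lc. As $c_+\leq1$, Bertini's theorem on a log resolution shows that $c_+(f_0+\lambda h)+(1-\frac\eta m)D_0$ is lc for general $\lambda\in\CC^*$. Rescaling $t$ preserves $D_0$ and turns $f_0+\lambda h$ into $f_0+h$. This proves \eqref{cone pair}.
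\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
    Write $S_B:=S(L_B;u_B)$ and $S:=S(L;u)$. By \eqref{base}, $A(u_B)\geq rS_B$.

    Suppose first that a general point of the center of $u$ lies over a non-special point $t$. Then $G_t$ is lc. By Lemma \ref{lex}(b) and \eqref{numerics}, every valuation $w$ on $P$ satisfies
    $$
        A(w)-\tfrac12w(G_t)\geq\tfrac12A(w)\geq\frac{N+1}{2b}S(bH;w)\geq\delta_0S(bH;w).
    $$
    Lemma \ref{product}(b) gives $A(u)-\frac12u(G)\geq rS_B+\delta_0(S-S_B)\geq\delta_0S$.

    Otherwise the center lies over a special point. Lemma \ref{special fiber}(a) with Lemma \ref{product}(b), and Proposition \ref{plus}, give
    \begin{align*}
        A(u)-c_-u(G)&\geq rS_B+2\delta_0(S-S_B),\\
        A(u)-c_+u(G)&\geq(2\delta_0-r)S_B.
    \end{align*}
    Add these inequalities and use \eqref{average}.
\end{proof}

\section{The computation of the \texorpdfstring{$\delta$}{delta}-invariant}\label{computation}

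Theorem \ref{pair} and Lemma \ref{cover}(b) control the valuations centered in the ramification divisor. For the others a rougher bound is enough.

\begin{lemma}\label{unramified}
    If the center of a valuation $v$ on $X$ is not contained in the ramification divisor, then $A(v)\geq rS(-K_X;v)$.
\end{lemma}
\begin{proof}
    Choose a point $q$ of the center at which $\pi$ is \'etale, and write $\pi(q)=(p,t)$. As local coordinates at $q$, take affine coordinates on $B$ centered at $t$, followed by affine coordinates on $P$ centered at $p$. Let $\nu$ be the lexicographic valuation, and let $\Omega$ be the Okounkov body of $-K_X$ with respect to $\nu$ \cite{LM}. The fiber $X_t$ is integral, because $G_t$ is reduced and nonzero. Let $\Omega_t$ be the Okounkov body of $-K_X|_{X_t}$ for the coordinates from $P$. We write $\Delta_j$ for the standard $j$-simplex.

    By the decomposition \eqref{eigenspaces} for $X_t\to P$, each section of $-kK_X|_{X_t}$ extends to a section of $\pi^*\cO_Y(kb,kb,e)$. Multiplying by the monomials of degree $kb'-e$ on $B$, we see that $\Omega\supset b'\Delta_m\times\Omega_t$. The volume of an Okounkov body is the normalized degree of the line bundle \cite[Theorem A]{LM}. So both sides have the same volume, and they are equal. Hence the first $m$ coordinates of the barycenter of $\Omega$ equal $b'/(m+1)=1/r$.

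    The body $\Omega_t$ lies in the positive orthant, contains $b\Delta_N\times b\Delta_N$, and has twice its volume. Each coordinate on $\Omega_t$ therefore has a log-concave probability density $\phi$ on $[0,\infty)$ with $\phi(0)\geq N/(2b)$. By log-concavity, $\phi(s)-\phi(0)\exp(-\phi(0)s)$ is first nonnegative and then nonpositive. Its integral is zero, so the mean of $\phi$ is at most $1/\phi(0)\leq2b/N\leq1/r$.

    Now let $D$ be a basis type divisor of level $k$, from a basis $(s_i)$ compatible with $v$ and $\nu$. The points $\nu(s_i)/k$ are distinct, and they account for asymptotically all points of $\Omega\cap\frac1k\ZZ^{2N+m}$. So their average tends to the barycenter of $\Omega$. By Lemma \ref{lex}(a), $(X,(r-o(1))D)$ is lc at $q$. Since $v(D)=S_k(-K_X;v)$, the lemma follows.
\end{proof}

\begin{theorem}\label{Fano main}
    Let $X$ be the Fano manifold of \S\ref{setup}, and let $J$ be given by \eqref{J def}. Then
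    $$
        \frac1{\delta(X)}=\frac b\ell+\frac{bJ}{2\ell+m(4N+30-4\ell)}.
    $$
    In particular, $\delta(X)$ is transcendental. It is computed by any extension of $\hat V$ to $X$.
\end{theorem}
\begin{proof}
    We must show that $\delta(X)=\delta_0$. If the center of $v$ lies in the ramification divisor, then $A(v)\geq\delta_0S(-K_X;v)$ by \eqref{anticanonical}, Theorem \ref{pair} and Lemma \ref{cover}(b). Otherwise the same inequality holds by Lemma \ref{unramified}, since $\delta_0<r$. By Theorem \ref{BJ}, $\delta(X)\geq\delta_0$.

    Conversely, let $v$ be an extension of $\hat V$ to $X$. By Lemma \ref{cover}(a), \eqref{derived} and \eqref{initial G},
    $$
        A(v)=2N+15+ma-\frac a2=2\ell+ma.
    $$
    The products of a $V$-compatible basis on $P$ with the monomials in $t$ form a $\hat V$-compatible basis on $Y$. By Lemma \ref{cover}(a) and Proposition \ref{S of V},
    $$
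        S(-K_X;v)\geq S(L;\hat V)=bS(H;V)+aS(L_B;\ord_o)=b(2+J)+\frac{ma}r.
    $$
    By \eqref{delta0}, $A(v)/S(-K_X;v)\leq\delta_0$. So equality holds, and $\delta(X)=\delta_0$. This number is transcendental because $J$ is.
\end{proof}

For instance, $(b,\ell,N,m)=(1,21,5250,10520)$ satisfies \eqref{parameters}, and gives a Fano manifold of dimension $21020$ whose threshold is a transcendental number slightly less than $21$.

\begin{proof}[Proof of Theorem \ref{main theorem}]
    Let $n\geq10^5$. Choose an odd integer $\ell$ with $n/1250-2<\ell\leq n/1250$, and put $b:=\ell-20$. The interval $[(n+1)/2,3n/5]$ has length greater than $2\ell$. It therefore contains an integer $m$ with $m\equiv-1\pmod\ell$ and $m\equiv n\pmod2$. Put $N:=(n-m)/2$. Then $N\geq n/5\geq250\ell$ and $2N+1\leq m\leq3N$, so \eqref{parameters} holds. The resulting Fano manifold has dimension $n$. By Theorem \ref{Fano main}, its threshold is transcendental, and
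    $$
        \delta(X)<\frac\ell b=1+\frac{20}{\ell-20}<1+\frac{25000}{n-27500}<1+\frac{10^5}n.
    $$

    For density, write a given rational number $r>1$ as $\ell/b$ with $\ell\geq b+20$. For every $N\geq250\ell$ there is an $m$ satisfying \eqref{parameters}. By Theorem \ref{Fano main} and the bound on $J$ in Proposition \ref{S of V}, the corresponding thresholds tend to $r$ as $N\to\infty$.
\end{proof}

\end{document}
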